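\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\DD{\mathbb{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\sF{\mathscr{F}}
\newcommand\sG{\mathscr{G}}
\newcommand\one{\mathbf{1}}
\newcommand\tn{\widetilde\nabla}
\newcommand\e{\mathrm{e}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\id{id}

\begin{document}

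\title[The spectral gap on loop spaces]
{Derivative formulas for Brownian bridges and their application to
the spectral gap on loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a compact Riemannian manifold in which every complete
geodesic contains a pair of conjugate points, for instance a manifold
of positive Ricci curvature. We prove that the Brownian bridge measure
satisfies a Poincar\'e inequality on each homotopy class of based loops
in $M$. The gradient may be defined by any metric connection with
skew-symmetric torsion. This solves the spectral gap problem for the
loop spaces of spheres and for the loop groups of compact simply
connected Lie groups, a problem which goes back to the work of Gross.
The essential spectrum of the Ornstein--Uhlenbeck operator is moreover
bounded away from zero, uniformly in the end points and the lifetime
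of the bridge. The proof uses a derivative formula for diffusions with
time-dependent drift to transfer the instability of long geodesics to
short pieces of a Brownian loop, at all time scales simultaneously.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a compact connected Riemannian manifold of dimension
$n\geq2$, with distance $d$ and Laplace--Beltrami operator $\Delta$,
and let $p_t$ be the kernel of $\e^{t\Delta}$. Given $x,y\in M$ and
$T>0$, we equip
\[
\Omega=\{\gamma\in C([0,T],M)\colon\gamma_0=x,\ \gamma_T=y\}
\]
with the law $\mu$ of the Brownian bridge. For $x=y$ this is the based
loop space of $M$ with its pinned Wiener measure.

Tangent vectors at $\gamma$ are the fields $t\mapsto U_th(t)$, where
$U$ is a stochastic parallel frame along $\gamma$ and $h$ is an
$\R^n$-valued $H^1$ function vanishing at $0$ and $T$. As in
\cite{Dr94}, the frame may come from the Levi-Civita connection or from
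any other metric connection with totally skew-symmetric torsion. One
obtains a gradient $D$, a Dirichlet form $\cE(F)=\int|DF|^2\,d\mu$ and
the Ornstein--Uhlenbeck operator $\cL=D^*D$. This paper is concerned
with the Poincar\'e inequality
\begin{equation}\label{eq:PI}
\int_\Omega(F-\Pi F)^2\,d\mu\leq C\int_\Omega|DF|^2\,d\mu,
\end{equation}
where $\Pi$ replaces $F$ by its mean over each homotopy class of paths.

\begin{remark}
If $M$ is simply connected, the left-hand side of \eqref{eq:PI} is the
variance of $F$. The inequality then says that $\e^{-t\cL}$ converges
to equilibrium exponentially fast in $L^2(\mu)$.
\end{remark}

\begin{example}\label{ex:group}
Let $M=G$ be a compact Lie group with a bi-invariant metric. The flat
connection for which right-invariant vector fields are parallel is
metric and has skew-symmetric torsion. For this connection
\[
\la DF,h\ra=\frac d{d\varepsilon}\Big|_{\varepsilon=0}
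F(\e^{\varepsilon h}\gamma),
\]
where $h$ takes values in the Lie algebra. This is the usual gradient
on the loop group, and it differs from the Levi-Civita gradient.
\end{example}

When the end point is left free, the Poincar\'e and log-Sobolev
inequalities hold over every compact manifold \cite{Fa94,CHL97}. Pinning
the end point changes the situation. On loop groups, Gross proved a
log-Sobolev inequality with an additional potential \cite{Gr91} and
identified the kernel of $\cL$ \cite{Gr93}. This left open whether
there is a gap above the kernel. Inequalities with a potential were
extended to compact manifolds by Aida \cite{Ai96} and by Gong and Ma
\cite{GM98}. Aida \cite{Ai98} proved irreducibility for simply
connected $M$, and Gong, R\"ockner and Wu \cite{GRW01} obtained
Poincar\'e inequalities for weighted forms. Driver and Lohrenz
\cite{DL96} proved a log-Sobolev inequality on loop groups for a
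different measure, the heat kernel measure.

Eberle \cite{Eb02} discovered that \eqref{eq:PI} can fail for simply
connected $M$. His examples contain a closed geodesic surrounded by
negative curvature, whose high iterates trap the Ornstein--Uhlenbeck
process. He also proved Poincar\'e inequalities on sets of loops with
bounded oscillation \cite{Eb03a} and studied the gap on discretized
loop spaces \cite{Eb03b}. On the positive side, \eqref{eq:PI} holds over
hyperbolic space, by Chen, Li and Wu \cite{CLW10}; see \cite{Ai00,Ai15}
for related results on manifolds with a pole. For compact simply
connected $M$ with $\Ric>0$, the strongest result we know is the weak
Poincar\'e inequality of \cite{CLW11}: for each $\alpha>0$ and small
$s$, the variance of $F$ is at most
$s^{-\alpha}\cE(F)+s\|F\|_\infty^2$. To our knowledge,
\eqref{eq:PI} has not been established for any compact simply connected
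manifold, including $S^2$ and $SU(2)$.

Our starting point is the method of Cheng and Thalmaier \cite{CT}. They
consider time-dependent operators $L_t=\Delta_t-\nabla^t\phi_t$ and
their conjugate semigroups. By evaluating the differential of a solution
on a damped parallel transport they obtain a derivative formula, from
which their functional inequalities follow. A Brownian bridge is an
$L_t$-diffusion for a static metric, with $\e^{-\phi_t/2}$ a fundamental
solution of the conjugate heat equation. The global lower bound on
$\Ric+\Hess\phi_t$ assumed in \cite{CT} is not available here in a
useful form, because of the cut locus. We therefore damp only by the
part of this tensor which is under control. The remainder produces a
term of order zero in $F$, as the Feynman--Kac potential does in
\cite[Theorem~3.1]{CT}, and this term vanishes on paths of small
diameter.

We prove the following (Theorem \ref{thm:main}). Suppose that
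\begin{equation}\label{eq:C}
\text{every geodesic }\R\to M\text{ contains a pair of conjugate points.}
\tag{C}
\end{equation}
Then \eqref{eq:PI} holds for all $x,y,T$ and for every connection as
above. In addition,
\[
\inf\sigma_{\rm ess}(\cL)\geq\lambda_0>0
\]
with $\lambda_0$ independent of $x$, $y$ and $T$. Condition
\eqref{eq:C} holds if $\Ric>0$, and so covers spheres and compact
semisimple groups. Eberle's examples show that it cannot be omitted.

The idea is that a loop can only leave every bounded part of $\Omega$
by covering a definite distance in a very short time. We look at the
smallest time scale on which this happens. On that scale a piece of the
loop is described by a fixed number of points, distributed according to
a Gibbs measure at low temperature. Either the discrete energy of these
points is not critical, or they lie on a long geodesic, which is
unstable by \eqref{eq:C}. In both cases a function concentrated on such
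loops has a definite amount of Dirichlet energy in the directions
supported by that piece.

Several ingredients are known. Martingale representations for the
bridge with the Hessian of $\log p_t$ as damping appear in
\cite{GM98,Ai00,Ai15}. Conditioning on dyadic times, local Poincar\'e
inequalities and the role of unstable geodesics at small times are due
to Eberle \cite{Eb03a,Eb03b}. The estimate at a saddle point is a
standard one for the Witten Laplacian \cite{Wi82}. What is new is the
scale-free estimate of Theorem \ref{thm:piece} and its summation over all
positions and scales in Theorem \ref{thm:tail}.

Section \ref{sec:bridge} fixes the notation and collects the heat kernel
estimates that we quote. The derivative formula is proved in Section
\ref{sec:der}. In Section \ref{sec:unstable} it is combined with
\eqref{eq:C} to treat one short piece of a loop, and Section
\ref{sec:tail} adds up the pieces. Section \ref{sec:gap} contains the
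main theorem and its application to positive Ricci curvature and to
loop groups.

\section{Brownian bridges and the gradient on loop space}\label{sec:bridge}

Let $\nabla$ be the Levi-Civita connection and let
\[
\tn_XY=\nabla_XY+\Theta_XY,
\]
where $(X,Y,Z)\mapsto\la\Theta_XY,Z\ra$ is a smooth $3$-form, possibly
zero. The connection $\tn$ is metric. It has the same geodesics as
$\nabla$ and the same Laplacian on functions. Constants $C,c>0$ may
change from line to line and depend only on $M$ and $\Theta$, unless a
subscript indicates otherwise. We write $\E$ for expectation under $\mu$
and $\|\cdot\|$ for the norm of $L^2(\mu)$.

Under $\mu$ the coordinate process is a semimartingale on $[0,T]$, see
\cite{Dr94,Hs02}. Let $U_t\colon\R^n\to T_{\gamma_t}M$ be its
$\tn$-horizontal lift, starting from a fixed orthonormal frame at $x$.
The transport $U_tU_s^{-1}$ is the limit in probability of the
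transports along inscribed geodesic polygons. Hence it depends only on
$\gamma|_{[s,t]}$, and reversing time replaces it by its inverse.

Let $H$ be the space of $h\in H^1([0,T],\R^n)$ with $h(0)=h(T)=0$,
normed by $|h|_H^2=\int_0^T|h'|^2\,dt$. For a cylinder function
$F=f(\gamma_{t_1},\dots,\gamma_{t_l})$, with $f$ smooth and
$0<t_1<\dots<t_l<T$, put $f_i=U_{t_i}^{-1}\nabla_if$ and define
$DF\in H$ by
\[
\la DF,h\ra_H=\sum_i\la f_i,h(t_i)\ra,\qquad h\in H.
\]
The operator $D$ is closable in $L^2(\mu)$ \cite{Dr94,DR92}. We denote
by $\DD$ the domain of its closure and by $\DD_b$ the set of bounded
elements of $\DD$, which is dense. The usual rules for products, maxima
and composition with Lipschitz functions apply. Each $F\in\DD_b$ is the
limit, in $\DD$ and almost surely, of uniformly bounded cylinder
functions.

For a closed interval $J\subset[0,T]$, let $H_J$ consist of the $h\in H$
that vanish outside $J$, and let $D_JF$ be the orthogonal projection of
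$DF$ onto $H_J$. If the intervals $J$ have disjoint interiors, the
spaces $H_J$ are orthogonal, so that
\begin{equation}\label{eq:orth}
\sum_J|D_JF|^2\leq|DF|^2 .
\end{equation}

\begin{remark}
For $h\in H_J$ we have $2\sup|h|\leq|J|^{1/2}|h|_H$. Smoothing $d$ on
$M\times M$ shows that $d(\gamma_s,\gamma_t)$ belongs to $\DD$ and that
its $D_J$-gradient has norm at most $|J|^{1/2}$. Such a bound is
preserved by finite maxima, and by $L^2$-limits of sequences bounded in
$\DD$. For every closed interval $I$ it follows that
$\diam\gamma(I)\in\DD_b$ and
\begin{equation}\label{eq:diam}
|D_J\diam\gamma(I)|\leq|J|^{1/2}.
\end{equation}
In the same way, $D_J\diam\gamma(I)=0$ if $I$ and $J$ have disjoint
interiors.
\end{remark}

We use three standard facts about the heat kernel, all for $0<t\leq1$.
First, there is $R>0$, smaller than the injectivity radius, such that
\begin{equation}\label{eq:H1}
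\log p_t(z,w)=-\frac{d(z,w)^2}{4t}-\frac n2\log(4\pi t)+q_t(z,w),
\end{equation}
where $q_t$ is bounded in $C^2(\{d\leq R\})$ uniformly in $t$
\cite{Ka77,Lu19}. Second, by \cite{Hs99},
\begin{equation}\label{eq:H2}
|\nabla\log p_t(\cdot,w)|+|\Hess\log p_t(\cdot,w)|\leq Ct^{-2}
\quad\text{on }M.
\end{equation}
Third, for Brownian motion $X$ started at $z$ and for $\ell>0$,
\begin{equation}\label{eq:H3}
p_t\leq Ct^{-n/2},\qquad
\mathbb P\Big(\sup_{s\leq t}d(z,X_s)\geq\ell\Big)\leq C\e^{-c_0\ell^2/t},
\end{equation}
with $c_0=c_0(M)>0$, see \cite{Hs02}.

For $u>0$ and $w\in M$ put $\phi=-2\log p_u(\cdot,w)$ and define the
field of endomorphisms
\[
\mathcal R_{u,w}=\Ric+\Hess\phi-\Theta_{\nabla\phi}
+\sum_{i=1}^n\big((\nabla_{e_i}\Theta)_{e_i}+\Theta_{e_i}^2\big),
\]
where $(e_i)$ is an orthonormal basis. Write $d=d(\cdot,w)$. For
$d\leq R$ and $u\leq1$, formula \eqref{eq:H1} gives
$|\nabla\phi|\leq d/u+C$ and $|\Hess\phi-\id/u|\leq Cd^2/u+C$. We may
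therefore fix $r_0\in{]0,R/2]}$, depending only on $M$ and $\Theta$, so
that
\begin{equation}\label{eq:Rbound}
\Big|\mathcal R_{u,w}-\frac{\id}u\Big|\leq\frac1{4u}+C
\qquad\text{if }d(\cdot,w)\leq r_0,\ u\leq1.
\end{equation}
Throughout the paper,
\[
r=r_0/2,\qquad\rho=r_0/4 .
\]

\begin{proposition}\label{prop:exit}
There are $\kappa\in{]0,1/4]}$ and $c_1>0$, depending only on $M$ and
$\Theta$, with the following property. If $\tau\leq1$ and
$d(z,w)\leq\kappa\rho$, then the bridge from $z$ to $w$ of duration
$\tau$ has diameter at least $\rho$ with probability at most
$C\e^{-c_1/\tau}$.
\end{proposition}

\begin{proof}
A path of diameter at least $\rho$ contains a point at distance at least
$\rho/2$ from $z$, and hence at least $\rho/4$ from $w$. By time
reversal it is enough to estimate the probability of reaching distance
$\rho/4$ from the starting point by time $\tau/2$. Up to that time the
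bridge has density
\[
p_{\tau/2}(\gamma_{\tau/2},w)/p_\tau(z,w)\leq C\e^{\kappa^2\rho^2/(4\tau)}
\]
with respect to Brownian motion, by \eqref{eq:H1} and \eqref{eq:H3}.
For Brownian motion the probability is at most
$C\e^{-c_0\rho^2/(8\tau)}$. It suffices to take $\kappa^2\leq c_0/4$.
\end{proof}

\section{Derivative formula}\label{sec:der}

Fix $I=[a,b]\subset[0,T]$ with $\tau=b-a\leq1$. For $t\in[a,b[$ let
$\sF_t$ be generated by the $\gamma_s$ with $s\leq t$ or $s\geq b$, and
write $\sG_I=\sF_a$. Given $\sG_I$, the path on $I$ is a Brownian bridge
from $\gamma_a$ to $\gamma_b$. Thus there is a standard
$(\sF_t)$-Brownian motion $B$ in $\R^n$ such that, on $[a,b[$,
\[
d\gamma_t=\sqrt2\,U_t\circ dB_t-\nabla\phi_t(\gamma_t)\,dt,\qquad
\phi_t=-2\log p_{b-t}(\cdot,\gamma_b).
\]
The generator is $L_t=\Delta-\nabla\phi_t$. Put
\[
A_t=\big(U_t^{-1}\mathcal R_{b-t,\gamma_b}U_t\big)^*,\qquad
A_t^\flat=\begin{cases}A_t&\text{if }d(\gamma_t,\gamma_b)\leq r_0,\\
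\id/(b-t)&\text{otherwise},\end{cases}
\]
and let $Q_{s,t}$, $a\leq s\leq t<b$, solve
\[
\partial_tQ_{s,t}=-A_t^\flat Q_{s,t},\qquad Q_{s,s}=\id.
\]
By \eqref{eq:Rbound} and Gronwall's lemma, along every path,
\begin{equation}\label{eq:Q}
|Q_{s,t}|\leq C\Big(\frac{b-t}{b-s}\Big)^{3/4},\qquad
|\partial_tQ_{s,t}|\leq C(b-t)^{-1/4}(b-s)^{-3/4}.
\end{equation}
The error caused by replacing $A$ with $A^\flat$ is measured by
\[
\xi_s=\frac1{\sqrt2}\int_s^bQ_{s,t}^*(A_t-A_t^\flat)^*\,dB_t .
\]

Let us check that $\sup_s\E|\xi_s|^2<\infty$. By \eqref{eq:H2} and
\eqref{eq:Q}, the integrand is bounded by
$C(b-t)^{-2}\one_{\{d(\gamma_t,\gamma_b)>r_0\}}$. The pair
$(\gamma_t,\gamma_b)$ has density
$p_t(x,z)p_{b-t}(z,w)p_{T-b}(w,y)/p_T(x,y)$, where $p_0(\cdot,y)$ is read
as $\delta_y$. For $t\geq(a+b)/2$ the first factor is bounded, and
\eqref{eq:H3} gives
\[
\mu\big(d(\gamma_t,\gamma_b)>r_0\big)\leq C_{I,T}\,\e^{-c_0r_0^2/(b-t)}.
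\]
This proves the assertion. By locality of the stochastic integral,
\begin{equation}\label{eq:xi0}
\xi_s=0\quad\text{a.s. on }\{\diam\gamma(I)\leq r_0\}.
\end{equation}

Now let $F=f(\gamma_{t_1},\dots,\gamma_{t_l})$ be a cylinder function.
By the Markov property, $\E[F\,|\,\sF_t]=u(t,\gamma_t)$, where
$u(t,\cdot)$ is a smooth function which depends on $\gamma_b$ and on the
$\gamma_{t_i}$ with $t_i\notin{]t,b[}$ as parameters. Set
\[
Y_t=U_t^{-1}\nabla u(t,\cdot)(\gamma_t).
\]
In particular, $U_aY_a$ is the gradient obtained by differentiating the
law of the bridge on $I$ with respect to its starting point.

\begin{theorem}\label{thm:der}
With this notation,
\begin{equation}\label{eq:rep}
F=\E[F\,|\,\sG_I]+\sqrt2\int_a^b\la Y_t,dB_t\ra,
\end{equation}
and for $a\leq s<b$,
\begin{equation}\label{eq:der}
Y_s=\E\Big[\sum_{s<t_i<b}Q_{s,t_i}^*f_i-F\,\xi_s\,\Big|\,\sF_s\Big].
\end{equation}
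\end{theorem}

\begin{proof}
Between consecutive times $t_i$ we have $(\partial_t+L_t)u=0$. After the
last $t_i$ in $]a,b[$ the function $u$ is constant in space and equal to
$F$. Only a compact subinterval of $[a,b[$ is therefore involved, and on
it all coefficients are smooth and bounded. It\^o's formula gives
\eqref{eq:rep}.

By the Weitzenb\"ock formula, $W=\nabla u$ satisfies
\[
(\partial_t+\tr\nabla^2-\nabla_{\nabla\phi_t})W=(\Ric+\Hess\phi_t)W .
\]
Moreover,
\[
\tr\tn^2W=\tr\nabla^2W+2\sum_i\Theta_{e_i}\nabla_{e_i}W
+\sum_i\big((\nabla_{e_i}\Theta)_{e_i}+\Theta_{e_i}^2\big)W .
\]
The first sum on the right is zero, because $\nabla W=\Hess u$ is
symmetric and $\Theta_{e_i}e_j=-\Theta_{e_j}e_i$. Consequently
\[
(\partial_t+\tr\tn^2-\tn_{\nabla\phi_t})W=\mathcal R_{b-t,\gamma_b}W .
\]
It\^o's formula on the frame bundle now shows that, between the times
$t_i$, the differential $dY_t-A_t^*Y_t\,dt$ is that of a martingale. At
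a time $t_i\in{]a,b[}$ the $i$-th argument of $f$ becomes a parameter,
so the chain rule gives
\[
Y_{t_i-}-Y_{t_i}=\E[f_i\,|\,\sF_{t_i}].
\]

Let $v\in\R^n$. Between the times $t_i$, the process
$\la Y_t,Q_{s,t}v\ra$ has drift $\la Y_t,(A_t-A_t^\flat)Q_{s,t}v\ra$,
and it vanishes for $t$ close to $b$. Hence
\[
\la Y_s,v\ra=\E\Big[\sum_{s<t_i<b}\la f_i,Q_{s,t_i}v\ra
-\int_s^b\la Y_t,(A_t-A_t^\flat)Q_{s,t}v\ra\,dt\,\Big|\,\sF_s\Big].
\]
By \eqref{eq:rep} and It\^o's isometry, the conditional expectation of
the integral equals $\E[F\la\xi_s,v\ra\,|\,\sF_s]$.
\end{proof}

We apply the formula to a partition. Let $J=[s_0,s_m]\subset[0,T]$ be
divided into $m\geq2$ intervals $I_j=[s_{j-1},s_j]$ of the same length
$\tau\leq1$. Write
\[
z_j=\gamma_{s_j},\qquad\omega_J=\max_{1\leq j\leq m}\diam\gamma(I_j),
\]
and let $\sG$ be generated by $z_0,\dots,z_m$ and the path outside $J$.
For a cylinder function $F$ we have
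$\E[F\,|\,\sG]=g(z_1,\dots,z_{m-1})$, where $g$ is smooth and depends on
the remaining variables as parameters.

\begin{corollary}\label{cor:grid}
There is a nonnegative $V\in L^1(\mu)$, vanishing a.s. on
$\{\omega_J\leq r_0\}$, such that for all cylinder functions $F$,
\begin{align}
\big\|F-\E[F\,|\,\sG]\big\|^2&\leq C\sum_{j=1}^m\E|D_{I_j}F|^2+\E[VF^2],
\label{eq:var}\\
\tau\,|\nabla_jg|^2&\leq\E\big[C|D_JF|^2+VF^2\,\big|\,\sG\big],
\qquad1\leq j\leq m-1.\label{eq:grad}
\end{align}
The constant $C$ does not depend on $J$, $m$ or $\tau$.
\end{corollary}

\begin{proof}
Consider first one interval $I=[a,b]$, and let $\Gamma_s$ be the sum in
\eqref{eq:der}. Fix the path and $k\in L^2(I,\R^n)$, and set
$h(t)=\int_a^tQ_{s,t}k_s\,ds$ for $t\in[a,b[$ and $h=0$ elsewhere. By
\eqref{eq:Q}, $h(t)\to0$ as $t\uparrow b$, and
\[
|h'(t)|\leq|k_t|+C(b-t)^{-1/4}\int_a^t(b-s)^{-3/4}|k_s|\,ds .
\]
By Hardy's inequality, the operator
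$\psi\mapsto u^{-1/4}\int_u^\infty v^{-3/4}\psi(v)\,dv$ is bounded on
$L^2(]0,\infty[)$. So $h\in H_I$ and $|h|_H\leq C\|k\|_{L^2(I)}$. Since
$\int_a^b\la\Gamma_s,k_s\ra\,ds=\la DF,h\ra_H$, we conclude that
$\int_a^b|\Gamma_s|^2\,ds\leq C|D_IF|^2$. Theorem \ref{thm:der} then
gives
\[
\big\|F-\E[F\,|\,\sG_I]\big\|^2=2\,\E\int_a^b|Y_s|^2\,ds
\leq C\,\E|D_IF|^2+4\,\E\Big[F^2\int_a^b|\xi_s|^2\,ds\Big].
\]
Given $\sG$, the pieces $\gamma|_{I_j}$ are independent. The conditional
variance is subadditive over independent variables, so \eqref{eq:var}
follows by summing over $I=I_1,\dots,I_m$.

The function $g$ depends on $z_j$ in three ways: through the argument of
$f$ at time $s_j$, if there is one, through the starting point of the
bridge on $I_{j+1}$, and through the end point of the bridge on $I_j$.
Let $w\in T_{z_j}M$ be a $\sG$-measurable unit vector, and put
$v=U_{s_j}^{-1}w$. The second contribution to $\la\nabla_jg,w\ra$ is
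given by \eqref{eq:der} with $I=I_{j+1}$ and $s=s_j$. It involves the
function $h^+(t)=Q_{s_j,t}v$, for which \eqref{eq:Q} yields
\[
h^+(s_j)=v,\qquad h^+(s_{j+1})=0,\qquad
\int_{I_{j+1}}|(h^+)'|^2\,dt\leq C/\tau .
\]
The third contribution is given by the same formula for the reversed
path. It involves a function $h^-$ on $I_j$ with $h^-(s_j)=v$,
$h^-(s_{j-1})=0$ and the same energy bound. Joining $h^-$ and $h^+$
gives $h\in H_J$ with $|h|_H^2\leq C/\tau$, and the three contributions
add up to
\[
\la\nabla_jg,w\ra=\E\big[\la DF,h\ra_H-F\la\xi^++\xi^-,w\ra\,\big|\,\sG\big].
\]
Here $\xi^\pm\in T_{z_j}M$ are the two error terms; they are square
integrable and independent of the choice of $F$. The Cauchy--Schwarz
inequality gives \eqref{eq:grad}. For $V$ we take a multiple of the sum
of all the quantities $\int|\xi_s|^2\,ds$ and $|\xi^\pm|^2$ that have
occurred. It vanishes on $\{\omega_J\leq r_0\}$ by \eqref{eq:xi0}.
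\end{proof}

\section{Unstable geodesics}\label{sec:unstable}

In this section and the next we assume \eqref{eq:C}. Then there is
$\Lambda>0$ such that the index form of every geodesic segment of length
at least $\Lambda$ has a negative direction. Otherwise there would be
arbitrarily long segments with nonnegative index form. After centring
them, a subsequence would converge to a complete geodesic whose index
form is nonnegative on each compact interval, and such a geodesic has no
conjugate points.

From now on $m\geq2$ is a fixed power of two with
$m\kappa\rho\geq\Lambda$. Consider the compact set
\[
\cZ=\Big\{(z_0,\dots,z_m)\in M^{m+1}\colon
\kappa\rho\leq\max_jd(z_{j-1},z_j)\leq r_0\Big\}.
\]
Given $z_0$, $z_m$ and $\tau$, let $\nu$ be the probability measure on
$M^{m-1}$ whose density in $z'=(z_1,\dots,z_{m-1})$ is proportional to
$\prod_{j=1}^mp_\tau(z_{j-1},z_j)$.

\begin{proposition}\label{prop:finite}
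For all sufficiently small $\tau$, all $z_0,z_m\in M$ and all
$g\in C^\infty(M^{m-1})$,
\[
\int\one_\cZ\,g^2\,d\nu\leq C\tau\int\big(|\nabla g|^2+g^2\big)\,d\nu .
\]
\end{proposition}

\begin{proof}
The discrete energy $S=\frac14\sum_jd(z_{j-1},z_j)^2$ is smooth near
$\cZ$. Suppose that a point of $\cZ$ is critical for $S$ as a function
of $z'$. The minimizing segments between consecutive points then join up
to a geodesic $\sigma\colon[0,m]\to M$ with $\sigma(j)=z_j$. All steps
have the same length, so $\sigma$ has length at least
$m\kappa\rho\geq\Lambda$. Hence there is a variation
$\sigma_\varepsilon$ with fixed end points along which the second
derivative of the energy is negative. We have
\[
S\big(\sigma_\varepsilon(0),\dots,\sigma_\varepsilon(m)\big)
\leq\frac14\int_0^m|\dot\sigma_\varepsilon|^2\,dt,
\]
with equality at $\varepsilon=0$. Therefore the Hessian of $S$ in $z'$
has a negative direction.

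It follows that every point of $\cZ$ has a neighbourhood
$O=O_0\times O'\times O_m$ with the following properties. All steps are
shorter than $2r_0$ on $O$. The set $O'$ is relatively compact in a
coordinate chart of $M^{m-1}$. If $\partial$ denotes the derivative in
the first coordinate, then
\[
\text{either}\quad|\partial S|\geq c\ \text{ on }O,\qquad
\text{or}\quad\partial^2S\leq-c\ \text{ on }O .
\]
Let $\e^{-\Psi}$ be the Lebesgue density of $\nu$ in this chart. By
\eqref{eq:H1}, the first two $\partial$-derivatives of $\Psi-S/\tau$ are
bounded on $O$, uniformly in $\tau$. In either case we obtain, for small
$\tau$,
\[
\tfrac14(\partial\Psi)^2-\tfrac12\partial^2\Psi\geq c/\tau\quad\text{on }O.
\]
For $\psi\in C_c^\infty(O')$, integration by parts gives
\[
0\leq\int\big(\partial\psi-\tfrac12\psi\,\partial\Psi\big)^2\,d\nu
=\int(\partial\psi)^2\,d\nu
-\int\big(\tfrac14(\partial\Psi)^2-\tfrac12\partial^2\Psi\big)\psi^2\,d\nu,
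\]
and so $\int\psi^2\,d\nu\leq C\tau\int|\nabla\psi|^2\,d\nu$. Choose
finitely many smooth functions $\zeta$, each compactly supported in such
a neighbourhood $O$, with $\sum\zeta^2\geq1$ on $\cZ$. Apply the last
inequality to $\psi=\zeta g$ and sum.
\end{proof}

\begin{theorem}\label{thm:piece}
There are $\tau_*,C_0>0$, depending only on $M$ and $\Theta$, with the
following property. Let $J\subset[0,T]$ be divided into $m$ intervals of
length $\tau\leq\tau_*$. If $F\in\DD_b$ vanishes outside
$\{\rho\leq\omega_J\leq r_0\}$, then
\[
\|F\|^2\leq C_0\,\E|D_JF|^2 .
\]
\end{theorem}

\begin{proof}
Let first $F$ be a cylinder function, and write $z=(z_0,\dots,z_m)$ and
$G=\E[F\,|\,\sG]$. Given the path outside the interior of $J$, the law
of $z'$ is $\nu$. Proposition \ref{prop:finite} and \eqref{eq:grad} give
\[
\E[G^2;\,z\in\cZ]\leq C\,\E|D_JF|^2+C\,\E[VF^2]+C\tau\|F\|^2 .
\]
Since $\|F\|^2=\|F-G\|^2+\|G\|^2$, adding \eqref{eq:var} yields
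\begin{equation}\label{eq:piece}
\|F\|^2\leq C\,\E|D_JF|^2+C\,\E[VF^2]+C\tau\|F\|^2+\E[G^2;\,z\notin\cZ].
\end{equation}
As $V\in L^1(\mu)$, bounded approximation extends \eqref{eq:piece} to
all $F\in\DD_b$.

Now let $F$ be as in the statement, so that $VF^2=0$. If $z\notin\cZ$,
there are two cases. If some step $d(z_{j-1},z_j)$ exceeds $r_0$, then
$G=0$. Otherwise all steps are shorter than $\kappa\rho$, and
Proposition \ref{prop:exit} gives
\[
G^2\leq\mu(\omega_J\geq\rho\,|\,\sG)\,\E[F^2\,|\,\sG]
\leq Cm\,\e^{-c_1/\tau}\,\E[F^2\,|\,\sG].
\]
For small $\tau$ the last two terms of \eqref{eq:piece} are therefore at
most $\frac12\|F\|^2$ in total.
\end{proof}

\section{Loops with large oscillation}\label{sec:tail}

Let $\tau_k=2^{-k}T$. The dyadic intervals of level $k$ are the
intervals $[(j-1)\tau_k,j\tau_k]$, $1\leq j\leq2^k$. Let
$\omega_k(\gamma)$ be the largest diameter of $\gamma(I)$ among them.
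For every $\gamma\in\Omega$,
\begin{equation}\label{eq:omega}
\omega_{k+1}\leq\omega_k\leq2\omega_{k+1},\qquad
\lim_{k\to\infty}\omega_k=0 .
\end{equation}

\begin{theorem}\label{thm:tail}
Assume \eqref{eq:C}. There is a sequence $\delta_N\to0$ such that, for
all large $N$ and all $F\in\DD$,
\[
\E\big[F^2;\,\omega_N\geq r\big]\leq8C_0\,\cE(F)+\delta_N\|F\|^2 .
\]
\end{theorem}

\begin{proof}
By density we may assume that $F\in\DD_b$. Let $k\geq4$ be so large that
$2^k\geq m$ and $\tau_k\leq\tau_*$. Let $\mathcal J_k$ be the partition
of $[0,T]$ into $2^k/m$ intervals $J$, each consisting of $m$ dyadic
intervals of level $k$. Then $\omega_k=\max_{J\in\mathcal J_k}\omega_J$.
We use the increasing thresholds and the margins
\[
\theta_k=r\Big(1-\frac1k\Big),\qquad
\varepsilon_k=\frac r{5(k+1)(k+2)} .
\]
For $J\in\mathcal J_k$ and $i=0,1,2$, put
\[
\Phi_J=\max\{\theta_k-\omega_J,\ \omega_{k+1}-\theta_{k+1}\},\qquad
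E_J^i=\{\Phi_J\leq i\varepsilon_k\}.
\]
These sets have three properties.

(a) \emph{$E_J^2\subset\{\rho\leq\omega_J\leq r_0\}$.} On $E_J^2$ we have
$\omega_J\geq\theta_k-2\varepsilon_k\geq r/2=\rho$. By \eqref{eq:omega},
also $\omega_J\leq2(\theta_{k+1}+2\varepsilon_k)\leq2r=r_0$.

(b) \emph{The sets $E_J^0$ with $J\in\mathcal J_k$, $k\geq N$, cover
$\{\omega_N\geq r\}$.} If $\omega_N\geq r$, then \eqref{eq:omega} shows
that there is a largest $k\geq N$ with $\omega_k\geq\theta_k$. The path
lies in $E_J^0$ for any $J\in\mathcal J_k$ with $\omega_J=\omega_k$.

(c) \emph{A path belongs to $\bigcup_{J\in\mathcal J_k}E_J^2$ for at most
two values of $k$.} If this happened for $k$ and for some $k'\geq k+2$,
we would have
\[
\theta_{k'}-2\varepsilon_{k'}\leq\omega_{k'}\leq\omega_{k+1}
\leq\theta_{k+1}+2\varepsilon_k .
\]
This is impossible, because $\varepsilon_{k'}\leq\varepsilon_k$ and
$\theta_{k'}-\theta_{k+1}\geq\theta_{k+2}-\theta_{k+1}=5\varepsilon_k$.

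For $i=0,1$ let $\chi=\big(1-(\Phi_J/\varepsilon_k-i)^+\big)^+$. This
function equals $1$ on $E_J^i$ and vanishes outside $E_J^{i+1}$. By
\eqref{eq:diam},
\[
|D_J\chi|^2\leq\varepsilon_k^{-2}m\tau_k\,\one_{E_J^{i+1}} .
\]
In view of (a), Theorem \ref{thm:piece} applies to $\chi F$. With
$\eta_k=2C_0\varepsilon_k^{-2}m\tau_k$ it gives
\[
\E[F^2;E_J^i]\leq2C_0\,\E\big[|D_JF|^2;E_J^{i+1}\big]
+\eta_k\,\E[F^2;E_J^{i+1}].
\]
Since $\eta_k=O(k^42^{-k})$, the last term cannot yet be summed over all
$J$ and $k$. We therefore insert the inequality for $i=1$ into the one
for $i=0$. As soon as $\eta_k\leq1$, this yields
\[
\E[F^2;E_J^0]\leq4C_0\,\E\big[|D_JF|^2;E_J^2\big]+\eta_k^2\,\|F\|^2 .
\]
By \eqref{eq:orth} and (c),
\[
\sum_{k\geq N}\sum_{J\in\mathcal J_k}\one_{E_J^2}|D_JF|^2\leq2|DF|^2 .
\]
Summing and using (b), we obtain the theorem with
$\delta_N=\sum_{k\geq N}2^k\eta_k^2$. This series converges, since its
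terms are $O(k^82^{-k})$.
\end{proof}

\section{Spectral gap}\label{sec:gap}

We come to the main result. Recall that $\cL\geq0$ is the self-adjoint
operator associated with $(\cE,\DD)$, and that $\Pi$ is the conditional
expectation given the homotopy class of the path with fixed end points.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected Riemannian manifold satisfying
\eqref{eq:C}, and let $\tn$ be a metric connection with totally
skew-symmetric torsion.
\begin{enumerate}[\rm(i)]
\item There is $\lambda_0>0$, depending only on $M$ and $\tn$, such that
$\sigma_{\rm ess}(\cL)\subset[\lambda_0,\infty[$ for all $x,y\in M$ and
$T>0$.
\item For all $x,y\in M$ and $T>0$ there is $\lambda_1>0$ such that
\[
\lambda_1\int_\Omega(F-\Pi F)^2\,d\mu\leq\int_\Omega|DF|^2\,d\mu,
\qquad F\in\DD .
\]
\end{enumerate}
\end{theorem}

The proof needs two propositions, neither of which uses \eqref{eq:C}.
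Let $N\geq1$ be such that $\tau_N\leq1$. Let
\[
z^N(\gamma)=(\gamma_{j\tau_N})_{0<j<2^N}\in M^{2^N-1},
\]
and let $\sG_N$ be the $\sigma$-field generated by $z^N$. Define
\[
\chi_N=\big(1-(\omega_N/r-1)^+\big)^+,\qquad K_NF=\E[\chi_NF\,|\,\sG_N].
\]
Thus $\chi_N=1$ if $\omega_N\leq r$, and $\chi_N=0$ if
$\omega_N\geq r_0$. By \eqref{eq:diam},
\begin{equation}\label{eq:chi}
|D\chi_N|^2\leq Tr^{-2}\one_{\{\omega_N\geq r\}},\qquad
\sum_I|D_I\chi_N|^2\leq\tau_Nr^{-2},
\end{equation}
where $I$ runs over the dyadic intervals of level $N$. For the second
bound, note that $D\omega_N$ agrees almost everywhere with
$D\diam\gamma(I')$ for an interval $I'$ at which the maximum is
attained, and that $D_I\diam\gamma(I')=0$ for $I\neq I'$.

\begin{proposition}\label{prop:compact}
For $F\in\DD$,
\begin{equation}\label{eq:Kvar}
\|\chi_NF-K_NF\|^2\leq C\,\cE(F)+C\tau_N\|F\|^2 .
\end{equation}
Moreover $K_NF=g_N(z^N)$ with $g_N\in W^{1,2}(M^{2^N-1})$, and almost
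everywhere
\begin{equation}\label{eq:Kgrad}
\tau_N|\nabla_jg_N|^2\leq C\,\E\big[|D(\chi_NF)|^2\,\big|\,\sG_N\big],
\qquad0<j<2^N.
\end{equation}
In particular, $K_N\colon\DD\to L^2(\mu)$ is compact.
\end{proposition}

\begin{proof}
It suffices to treat $F\in\DD_b$. We use Corollary \ref{cor:grid} for
$J=[0,T]$, divided into $2^N$ intervals. Let $F_i$ be uniformly bounded
cylinder functions converging to $\chi_NF$ in $\DD$ and almost surely.
Since $V\chi_NF=0$, dominated convergence gives $\E[VF_i^2]\to0$.
Passing to the limit in \eqref{eq:var}, and using \eqref{eq:orth} and
\eqref{eq:chi}, we obtain \eqref{eq:Kvar}.

The law of $z^N$ has a smooth positive density on the compact manifold
$M^{2^N-1}$. Applying \eqref{eq:grad} to the differences $F_i-F_{i'}$
shows that the conditional expectations of the $F_i$ form a Cauchy
sequence in $W^{1,2}$. Along a subsequence, \eqref{eq:grad} passes to the
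limit almost everywhere and becomes \eqref{eq:Kgrad}. So $F\mapsto g_N$
is bounded from $\DD$ to $W^{1,2}$, and compactness follows from
Rellich's theorem.
\end{proof}

The next statement is known, see \cite{Gr93,Ai98}. We include a proof
because it follows quickly from \eqref{eq:Kgrad}.

\begin{proposition}\label{prop:kernel}
If $F\in\DD$ and $DF=0$, then $F=\Pi F$.
\end{proposition}

\begin{proof}
Replacing $F$ by $\frac2\pi\arctan F$, we may assume that $|F|\leq1$.
Let $O_N\subset M^{2^N-1}$ be the open set on which all $2^N$ steps,
including those from $x$ and to $y$, are shorter than $\kappa\rho$. By
Proposition \ref{prop:exit},
\[
\mu(\omega_N\geq r\,|\,\sG_N)\leq\beta_N:=C2^N\e^{-c_1/\tau_N}
\quad\text{on }\{z^N\in O_N\}.
\]
On this event we thus have $|K_NF-\E[F\,|\,\sG_N]|\leq\beta_N$. Since
$D(\chi_NF)=F\,D\chi_N$, it follows from \eqref{eq:chi} and
\eqref{eq:Kgrad} that $g_N$ has a locally Lipschitz version on $O_N$
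with
\[
|\nabla_jg_N|^2\leq C2^N\beta_N .
\]
Every path satisfies $z^N(\gamma)\in O_N$ for large $N$. By martingale
convergence, $g_N(z^N(\gamma))\to F(\gamma)$ for all $\gamma$ in a set
$\Omega'$ of full measure.

Let $\gamma^0,\gamma^1\in\Omega'$ be homotopic. They can be joined by a
homotopy $(\gamma^s)_{0\leq s\leq1}$ in $\Omega$ such that
$s\mapsto\gamma^s_t$ is $\ell$-Lipschitz, with $\ell$ independent of $t$.
Indeed, take any homotopy, select finitely many of its paths so that
consecutive ones are at uniform distance less than $r_0$, and
interpolate along minimizing geodesics. By uniform continuity, the curve
$s\mapsto z^N(\gamma^s)$ lies in $O_N$ for large $N$. Therefore
\[
\big|g_N(z^N(\gamma^0))-g_N(z^N(\gamma^1))\big|
\leq C\ell\,2^N(2^N\beta_N)^{1/2}\longrightarrow0,
\]
and $F(\gamma^0)=F(\gamma^1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\|F-\chi_NF\|^2\leq\E[F^2;\omega_N\geq r]$. Theorem
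\ref{thm:tail} and \eqref{eq:Kvar} therefore give a constant $C_1$,
depending only on $M$ and $\Theta$, such that for large $N$,
\begin{equation}\label{eq:final}
\|F-K_NF\|^2\leq C_1\,\cE(F)+C_1(\delta_N+\tau_N)\|F\|^2,\qquad F\in\DD .
\end{equation}
Let $\lambda\in\sigma_{\rm ess}(\cL)$. By Weyl's criterion there is a
sequence $F_i\in\DD$, orthonormal in $L^2(\mu)$, with
$\cE(F_i)\to\lambda$. It converges weakly to zero in $\DD$, so
$\|K_NF_i\|\to0$ for each fixed $N$, by Proposition \ref{prop:compact}.
Now \eqref{eq:final} yields $1\leq C_1\lambda+C_1(\delta_N+\tau_N)$.
Letting $N\to\infty$ proves (i) with $\lambda_0=1/C_1$.

By (i), zero is an isolated point of the spectrum. Hence there is
$\lambda_1>0$ with $\lambda_1\|F-F_0\|^2\leq\cE(F)$ for all $F\in\DD$,
where $F_0$ is the orthogonal projection of $F$ onto $\ker\cL$. By
Proposition \ref{prop:kernel}, $F_0$ lies in the range of the orthogonal
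projection $\Pi$. Thus $\|F-\Pi F\|\leq\|F-F_0\|$, which proves (ii).
\end{proof}

We finish with the two cases mentioned in the introduction. If $\Ric>0$,
the second variation argument of Bonnet and Myers shows that every
sufficiently long geodesic contains conjugate points. So \eqref{eq:C}
holds, and we obtain the following.

\begin{corollary}\label{cor:ricci}
Let $M$ be compact and simply connected with $\Ric>0$, for example
$M=S^n$ with $n\geq2$. For all $x,y\in M$ and $T>0$, the
Ornstein--Uhlenbeck operator of the Levi-Civita connection has a
spectral gap: there is $\lambda_1>0$ such that
\[
\big\|\e^{-t\cL}F-\mu(F)\big\|\leq\e^{-\lambda_1t}\,\big\|F-\mu(F)\big\|,
\qquad F\in L^2(\mu),\ t\geq0 .
\]
\end{corollary}

A bi-invariant metric on a compact simply connected Lie group has
positive Ricci curvature. Theorem \ref{thm:main}, applied to the
connection of Example \ref{ex:group}, therefore answers the question
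left open by \cite{Gr91,Gr93}.

\begin{corollary}\label{cor:group}
Let $G$ be a compact connected and simply connected Lie group with a
bi-invariant metric, and let $\mu$ be the pinned Wiener measure on the
group of loops of duration $T$ based at the identity. There is
$\lambda_1>0$ such that, for every cylinder function $F$,
\[
\lambda_1\operatorname{Var}_\mu(F)\leq\int\sup_{|h|_H\leq1}
\Big|\frac d{d\varepsilon}\Big|_{\varepsilon=0}
F(\e^{\varepsilon h}\gamma)\Big|^2\,\mu(d\gamma).
\]
\end{corollary}

\begin{remark}
The proof gives no explicit value of $\lambda_1$. We do not claim that
\eqref{eq:C} is necessary for \eqref{eq:PI}, and we leave open whether
a log-Sobolev inequality without potential holds in any of these cases.
\end{remark}

\end{document}
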